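\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{theoremm}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cons}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remmark}[theoremm]{Remark}

\newcommand{\Mn}{\mathcal M^{\mathrm{or},\le n}_{\mathrm{FG}}}
\newcommand{\Mon}{\mathcal M^{\heartsuit,\le n}_{\mathrm{FG}}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\mC}{\mathcal C}
\newcommand{\ot}{\otimes}
\newcommand{\op}{\mathrm{op}}
\newcommand{\pic}{\mathfrak{pic}}
\newcommand{\slo}{\mathfrak{sl}_1}
\newcommand{\glo}{\mathfrak{gl}_1}
\DeclareMathOperator{\Br}{Br}
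\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tot}{Tot}

\title[The Brauer group of the $E(n)$-local sphere]{Oriented formal groups and\\ the Brauer group of the $E(n)$-local sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Brauer group of the $E(n)$-local sphere is the direct sum of the Brauer group of $\Z_{(p)}$ and a second cohomology group of the moduli stack of oriented formal groups of height $\le n$. This holds at every prime and every height. The second summand vanishes if $p$ is odd and $2p>n^2+n$, has order four if $p=2$ and $n=1$, and forms a pro-zero tower as $n$ grows.
\end{abstract}

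\maketitle

\section*{Introduction}

Gregoric \cite{Gre} identifies $E(n)$-local spectra with quasi-coherent sheaves on $\Mn$, the open substack of oriented formal groups of height $\le n$. This stack has a flat cover by the spectrum of a regular local ring. It also has a finite stratification by height, whose open stratum is rational. We use these two features to determine the Brauer group of the $E(n)$-local sphere $L_nS$.

\subsection*{Background on Brauer groups of ring spectra}

The Brauer group $\Br(R)$ of an $\mathbb E_\infty$-ring $R$ classifies Azumaya $R$-algebras up to Morita equivalence \cite{BRS}, \cite{Toen}. Equivalently, it classifies invertible compactly generated $R$-linear $\infty$-categories. For connective $R$, Antieau and Gepner \cite{AG}, extending work of To\"en \cite{Toen}, prove that
$$
\Br(R)\cong \mathrm H^1_{\text{\'et}}(\Spec \pi_0R;\Z)\times \mathrm H^2_{\text{\'et}}(\Spec\pi_0R;\mathbf G_m).
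$$
Hence $\Br(L_0S)$ is the classical group $\Br(\Q)$, and
\begin{equation}\label{connective}
\Br(S_{(p)})\cong\Br(\Z_{(p)})=\ker\big(\Br(\Q)\to\Br(\Q_p)\big).
\end{equation}

The rings $L_nS$ with $n\ge1$ lie between these two, and are not connective. Published calculations for non-connective rings mostly concern subgroups defined by a splitting condition. Gepner and Lawson \cite{GL} find the classes over $\mathrm{KO}$ that are split by $\mathrm{KU}$. Antieau, Meier and Stojanoska \cite{AMS} study the \'etale-locally trivial classes over $\mathrm{KO}$ and $\mathrm{TMF}$. Mor \cite{Mor1}, \cite{Mor2} studies the $K(n)$-local classes split by the Lubin--Tate spectrum, and computes them for $n=1$. Hopkins and Lurie \cite{HL} show that the $K(n)$-local Brauer group of a Lubin--Tate spectrum is itself large.

One categorical level down, Hovey and Sadofsky \cite{HSa} prove that $\Pic(L_nS)\cong\Z$ if $2p-2>n^2+n$, while $\Pic(L_1S)\cong\Z\oplus\Z/2$ at $p=2$. As far as we know, $\Br(L_nS)$ has not been determined for any $n\ge1$.

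\subsection*{The main results}

Let $\Mon$ be the ordinary stack of $(p)$-local formal groups of height $\le n$, and $\omega$ its line bundle of invariant differentials. We call an $\mathbb E_\infty$-ring $E$ \emph{even periodic} if $\pi_*E=\pi_0E[u^{\pm1}]$ with $|u|=2$. We call it a \emph{chart} if moreover its formal group defines a faithfully flat map $\Spec\pi_0E\to\Mon$. Lubin--Tate spectra of height $n$ are charts. Write $E^\bullet=E^{\ot(\bullet+1)}$. Our starting point is the symmetric monoidal equivalence
\begin{equation}\label{descent}
L_n\Sp\simeq\QCoh(\Mn)\simeq\Tot(\Mod_{E^\bullet})
\end{equation}
of \cite[Corollary 3.2.6, Theorem 3.3.1]{Gre}, valid for every chart. It rests on the Hopkins--Ravenel theorem that Lubin--Tate spectra are descendable over $L_nS$, see \cite[Theorem 4.18]{Mat}.

Let $\slo=\tau_{\ge1}\glo$ be the connected cover of the spectrum of units, and set
$$
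\mathrm H^2(\Mn;\slo):=\pi_{-2}\Tot\slo(E^\bullet).
$$
This group does not depend on the chart.

\begin{theoremm}[Theorem \ref{main}]\label{A}
For every prime $p$ and every $n\ge1$, there is an isomorphism, natural in $n$,
$$
\Br(L_nS)\cong\Br(\Z_{(p)})\oplus\mathrm H^2(\Mn;\slo).
$$
The first summand is the image of $\Br(S_{(p)})$. The second is the kernel of rationalization.
\end{theoremm}

\begin{proof}[Sketch of proof]
We split a given Azumaya algebra over a Lubin--Tate spectrum $E$, starting at the closed point and moving outward one height at a time. The two pullbacks of the splitting to $E\ot E$ differ by an invertible module. We show that its homotopy is projective on each height stratum, and then glue the strata. If the algebra is rationally trivial, a divisor argument trivializes this module, and the remaining obstruction lies in $\mathrm H^2(\Mn;\slo)$. Conversely, each class in this group defines a twisted form of $L_n\Sp$. We produce its compact generators one monochromatic layer at a time.
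\end{proof}

\begin{theoremm}[Subsection \ref{calc}]\label{B}
Let $\Br^{\mathrm{ex}}_n$ denote the kernel of $\Br(L_nS)\to\Br(\Q)$.
\begin{enumerate}[label=(\roman*)]
\item The group $\Br^{\mathrm{ex}}_n$ has a finite filtration whose quotients are subquotients of $\mathrm H^{2k+2}(\Mon;\omega^{k})$, where $k$ is a positive multiple of $p-1$. In particular, it is $p$-power torsion.
\item If $p$ is odd and $2p>n^2+n$, then $\Br(L_nS)\cong\Br(\Z_{(p)})$.
\item If $p=2$, then $\Br^{\mathrm{ex}}_1$ has order four.
\item For every $p$ and $n$, the map $\Br^{\mathrm{ex}}_N\to\Br^{\mathrm{ex}}_n$ is zero for $N\gg n$. Hence $\Br(S_{(p)})\cong\varprojlim_n\Br(L_nS)$.
\end{enumerate}
\end{theoremm}

\begin{remmark}
These statements concern all Azumaya algebras, with no splitting condition imposed. For $n\ge2$ and primes outside the range of (ii), we do not evaluate the cohomology group in Theorem \ref{A} explicitly.
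\end{remmark}

\subsection*{Outline of the paper}

\subsubsection*{Section 1}
This preparatory section supplies the splitting over a Lubin--Tate spectrum. The plan of reducing to Morava $K$-theory and then lifting comes from \cite{HL}. We also use Strickland's observation \cite{Str} that products on such quotients differ by Bockstein operations, and an argument familiar from differentiably simple rings \cite{Blo}.

\subsubsection*{Section 2}
The ring $\pi_0(E\ot E)$ is not Noetherian, so the usual description of invertible modules is not available for $E\ot E$. The height stratification takes its place. We then compare with the generic point, adapting the proof of Auslander and Goldman \cite{AuG} that the Brauer group of a regular domain embeds into that of its fraction field.

\subsubsection*{Section 3}
We prove Theorems \ref{A} and \ref{B}. The descent formalism follows \cite{MS} and \cite{GL}. Gluing compact generators is an idea of \cite{Toen}, which we carry out with two results of Efimov \cite{Efi}.

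\section{Splitting over the Lubin--Tate cover}

Graded rings and modules in this paper are modules over some $\pi_0R[u^{\pm1}]$. Ideals, simplicity and centers are meant in the graded sense. The \emph{rank} (or dimension) of a graded module is the sum of its ranks in degrees $0$ and $1$.

\subsection{Azumaya algebras and Bockstein operations}

\begin{definition}
Let $R$ be an $\mathbb E_\infty$-ring. An $\mathbb E_1$-$R$-algebra $A$ is \emph{Azumaya} if it is perfect as an $R$-module, the functor $A\ot_R-$ is conservative, and $A\ot_RA^\op\to\End_R(A)$ is an equivalence.

A \emph{splitting} of $A$ over an $\mathbb E_\infty$-$R$-algebra $R'$ is an $A\ot_RR'$-module $L$, perfect over $R'$, such that $A\ot_RR'\to\End_{R'}(L)$ is an equivalence. We write $\Spl_A(R')$ for the space of splittings.
\end{definition}

\begin{remark}\label{morita}
We use the following facts from Morita theory, see \cite[Section 3]{AG}. The class of $A$ vanishes in $\Br(R')$ if and only if a splitting exists. For two splittings $L$ and $L'$, the $R'$-module $N=\Hom_{A\ot_RR'}(L,L')$ is invertible, and $N\ot_{R'}L\simeq L'$. Thus $\Spl_A(R')$ is either empty or a torsor under the Picard space of $R'$. Finally, $A$ is a compact generator of $A\ot_RA^\op$-modules, with endomorphism ring $R$.

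We also use that $\Pic(R)=\{R,\Sigma R\}$ if $R$ is even periodic and $\pi_0R$ is a regular Noetherian factorial domain \cite[Theorem 2.4.6]{MS}.
\end{remark}

\begin{cons}\label{quot}
Let $R$ be even periodic and $t\in\pi_0R$. The $\mathbb E_2$-ring $S[z]=\Sigma^\infty_+\mathbf N$ has a cell structure with even cells, so $z\mapsto t$ extends to an $\mathbb E_2$-map $S[z]\to R$, see \cite[Section 3]{ABM}. Base change along this map is monoidal. Applied to the $S[z]$-algebra $S=S[z]/z$, it makes $R/t$ into an $\mathbb E_1$-$R$-algebra with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The fiber of the multiplication $R/t\ot_RR/t\to R/t$ is $\Sigma R/t$ as a bimodule. Indeed, grade $S[z]$ with $z$ in weight one. The corresponding fiber over $S[z]$ is $\Sigma S$ in weight one, and a graded bimodule concentrated in one weight is determined by its underlying spectrum.
\item For any $\mathbb E_1$-$R$-algebra $\Lambda$, the $t$-Bockstein spectral sequence with first page $\pi_*(\Lambda/t)$ is multiplicative. This is because it arises by base change from the $z$-adically filtered algebra $S[z]$. Its differentials are therefore derivations of degree $-1$. The first one is induced by $q\colon R/t\to\Sigma R\to\Sigma R/t$.
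\end{enumerate}
As in any Bockstein spectral sequence, the boundaries are the reductions of $t$-power torsion elements of $\pi_*\Lambda$. If this torsion is bounded, then it vanishes exactly when all differentials do.
\end{cons}

\subsection{Reduction to the residue field}

From here through Proposition \ref{lift}, $R$ is even periodic and $\pi_0R$ is a complete regular local ring. Let $k$ be its residue field and $t_1,\dots,t_d$ a regular system of parameters. Let $A$ be an Azumaya $R$-algebra. Taking tensor products over $R$, we set
$$
B_j=R/t_1\ot\cdots\ot R/t_j,\qquad K=B_d,\qquad\overline A=\pi_*(A\ot K).
$$
So $\overline A$ is a finite-dimensional algebra over $K_*=k[u^{\pm1}]$. The map $q$ on the $i$-th factor defines $Q_i\colon K\to\Sigma K$. These maps anticommute, square to zero, and act on $\overline A$ as derivations. For $I\subseteq\{1,\dots,d\}$, let $Q_I=\prod_{i\in I}Q_i$.

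\begin{lemma}\label{simple}
The algebra $\overline A$ is simple, and its center is $K_*$.
\end{lemma}

\begin{proof}
\emph{Step 1: no homogeneous element $Q_i(y)$ is a unit.} Let $B=\bigotimes_{l\ne i}R/t_l$ and $\Lambda=A\ot B$. Then $Q_i(y)$ is the reduction of some $a\in\pi_*\Lambda$ with $t_ia=0$. If it is a unit in $\overline A$, then by finite-dimensionality it is a unit in the subalgebra $\pi_*\Lambda/t_i$. By Nakayama's Lemma, $a$ is a unit. Hence $A\ot B[t_i^{-1}]=0$, although $B[t_i^{-1}]\neq0$. This contradicts conservativity.

\emph{Step 2: up to Koszul signs, $\End_{K_*}(\overline A)$ is spanned by the operators $y\mapsto a\,Q_I(y)\,b$ with $a,b\in\overline A$.} The Azumaya condition identifies $A\ot A^\op\ot K$ with the endomorphisms of the right $K$-module $A\ot K$. Its homotopy is therefore $\End_{K_*}(\overline A)$. By the K\"unneth formula, it is spanned by products of elements $a\in\pi_*(A\ot K)$ and $b\in\pi_*(A^\op\ot K)$. The element $a$ acts by left multiplication. The element $b$ acts by right multiplication, except that the product $\mu$ of $K$ is replaced by its opposite.

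It thus suffices to show that the maps $\mu\circ(Q_I\ot Q_J)$ span $\pi_*\Hom_R(K\ot K,K)$. Now $\pi_*\Hom_R(R/t_i,K)$ has a basis consisting of the inclusion and its composite with $q$. The claim follows from the K\"unneth formula.

\emph{Step 3: simplicity.} By Step 2, a proper two-sided ideal that is stable under all $Q_i$ is zero. Let $\mathfrak M$ be a maximal two-sided ideal. Consider the set of $y$ with $Q_I(y)\in\mathfrak M$ for all $I$. By the Leibniz rule, it is a proper stable ideal containing $\mathfrak M^{d+1}$. So $\mathfrak M$ is nilpotent.

If $Q_i\mathfrak M\not\subseteq\mathfrak M$, then the ideal $\mathfrak M+Q_i\mathfrak M$ contains $1$. Some $Q_i(y)$ is then a unit, contrary to Step 1. Hence $\mathfrak M$ is stable, and so zero.

\emph{Step 4: the center.} Derivations preserve the center, and its nonzero homogeneous elements are units. By Step 1, each $Q_i$ kills the center. By Step 2, multiplication by a central element of $\overline A$ is then central in $\End_{K_*}(\overline A)$, so it is a scalar.
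\end{proof}

\begin{lemma}\label{idem}
Suppose $d\ge1$. There is an idempotent $e\in\pi_0(A\ot B_{d-1})$ such that $\overline Ae$ is a simple $\overline A$-module.
\end{lemma}

\begin{proof}
Write $t=t_d$. The ring $\pi_0(A\ot B_{d-1})$ is finite over a complete discrete valuation ring with uniformizer $t$. So $1$ is a sum of orthogonal idempotents with local corner rings. Since $A\ot B_{d-1}[t^{-1}]\ne0$, one of them, $e$, is not $t$-power torsion. Let $\Lambda=e(A\ot B_{d-1})e$. Then $D=\pi_*(\Lambda/t)=e\overline Ae$ is simple by Lemma \ref{simple}.

Let $T\subseteq\pi_*\Lambda$ be the $t$-power torsion ideal. Its degree zero part is a proper ideal of finite length in a local ring, hence nilpotent. A product of $2m$ homogeneous elements contains $m$ disjoint consecutive blocks of even degree. So $T$ is nilpotent too.

Suppose that $T\ne0$, and let $\beta\colon D\to D$ be the first nonzero Bockstein differential. Its image $\beta(D)$ lies in the reduction of $T$, so it is nilpotent. It is closed under products, since $\beta(y)\beta(z)=\beta(y\beta(z))$. Choose a homogeneous $b\ne0$ in it with $\beta(D)b=0$. For all homogeneous $y,z\in D$ we get
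$$
0=\beta(yz)\,b=\beta(y)\,z\,b\pm y\,\beta(z)\,b=\beta(y)\,z\,b.
$$
Thus $\beta(D)\,D\,b=0$, which is impossible in a simple ring.

Hence $T=0$ and $D=\pi_*\Lambda/t$. In particular, the degree zero part of $D$ is local, so $e$ is primitive in $\overline A$.
\end{proof}

\subsection{Lifting a splitting}

\begin{prop}\label{lift}
If $\overline A\cong\End_{K_*}(W)$ for a graded $K_*$-module $W$, then $A$ splits over $R$.
\end{prop}

\begin{proof}
By descending induction on $j$, we construct a perfect $A\ot B_j$-module $L_j$ for which the unit induces an isomorphism
$$
\pi_*R/(t_1,\dots,t_j)\cong\pi_*\End_{A\ot B_j}(L_j).
$$
For $L_d$, take a summand of $A\ot K$ whose homotopy is a simple module.

Suppose $M=L_j$ is given, with $j\geq 1$. Write $t=t_j$ and $\Lambda=A\ot B_{j-1}$. Let $Y$ be $M$ regarded as a $\Lambda$-module. Let $R'$ be the completed localization of $R$ at the prime $\mathfrak p=(t_1,\dots,t_j)$. It is even periodic and flat over $R$, and $t_1,\dots,t_j$ is a regular system of parameters for $\pi_0R'$.

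\emph{Claim. If $Z$ is an iterated extension of $r\ge1$ copies of $Y$, then $R'\ot Z/t\ne0$.}

By Lemma \ref{simple} for $R'$, the algebra $\pi_*(R'\ot\Lambda/t)$ is simple. Since $M$ is perfect, the module $\pi_*(R'\ot M)$ over it has endomorphism ring $\kappa(\mathfrak p)[u^{\pm1}]$. So this module is simple. Let $e\in\pi_0(R'\ot\Lambda)$ be given by Lemma \ref{idem}. Then $e\pi_*(R'\ot Y)$ is one-dimensional over $\kappa(\mathfrak p)[u^{\pm1}]$, and so lies in a single parity. The long exact sequences for the homological functor $e\pi_*$ therefore break into short ones, and $R'\ot Z\ne0$. Since $Z[t^{-1}]=0$, the Claim follows.

Every nonzero map $c\colon M\to\Sigma^2M$ becomes an equivalence over $R'$. So if $Z$ is as in the Claim and $Z/t$ is the fiber of such a map $c$, then $c=0$.

We use this to build a tower of $\Lambda$-modules $X_r$, where $X_r$ is an iterated extension of $r$ copies of $Y$ and $X_r/t\simeq M\oplus\Sigma M$. Put $X_1=Y$. By Construction \ref{quot}(a), the counit $Y/t\to M$ is the fiber of a map $M\to\Sigma^2M$. That map vanishes, so $Y/t\simeq M\oplus\Sigma M$, with the counit as the first projection.

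Given $X_r$, let $f\colon X_r\to\Sigma Y$ be adjoint to the projection $X_r/t\to\Sigma M$. Let $X_{r+1}$ be its fiber. Consider
$$
f/t\colon M\oplus\Sigma M\to\Sigma M\oplus\Sigma^2M.
$$
The two components of odd degree vanish, and the component $\Sigma M\to\Sigma M$ is the identity. So $X_{r+1}/t$ is the fiber of the remaining component $M\to\Sigma^2M$, which must vanish. Hence $X_{r+1}/t\simeq M\oplus\Sigma M$, and the map to $X_r/t$ is the projection onto the summand $M$.

Let $L=\varprojlim_rX_r$. It is $t$-complete and $L/t\simeq M$. By Nakayama's Lemma for complete modules, $\pi_*L$ is finitely generated over the regular ring $\pi_*B_{j-1}$. So $L$ is perfect over $B_{j-1}$. As $A$ is a perfect bimodule, $L$ lies in the thick subcategory generated by $A\ot L$. Thus $L$ is perfect over $\Lambda$.

The ring $\End_\Lambda(L)$ is $t$-complete, and its reduction modulo $t$ is the even ring $\End_{\Lambda/t}(M)$. So it is even and $t$-torsion-free, and its $\pi_0$ is a quotient $\pi_0R/\mathfrak a$ with $(\mathfrak a,t)=\mathfrak p$. Therefore $\pi_0R/\mathfrak a$ is regular local of dimension $d-j+1$. The elements $t_1,\dots,t_{j-1}$ act nilpotently on any perfect $\Lambda$-module, so they lie in $\mathfrak a$. By dimension, they generate it. We may take $L_{j-1}=L$.

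At the end we have $\End_A(L_0)\simeq R$. Applying Remark \ref{morita} to the bimodule $\End_R(L_0)$ gives $\End_R(L_0)\simeq A\ot\End_A(L_0)\simeq A$.
\end{proof}

\begin{remark}
The proof uses that $A\ot-$ is conservative on all $R$-modules, including those on which some $t_i$ is invertible. The $K(n)$-local Azumaya algebras of \cite{HL} need not have this property.
\end{remark}

From now on, unadorned tensor products are smash products. For $k\subseteq\overline{\F}_p$, let $E_k$ be the Lubin--Tate spectrum of the height $n$ Honda formal group over $k$.

\begin{corollary}\label{splitE}
Every Azumaya $L_nS$-algebra $A$ splits over $E_k$ for some finite field $k$, and hence over $E_{\overline{\F}_p}$.
\end{corollary}

\begin{proof}
Choose the algebras $R/t_i$ over $E_{\F_p}$, and extend scalars to $R=E_{\overline{\F}_p}$. By Lemma \ref{simple} and the graded Wedderburn theorem, the reduction $\overline A$ of $A\ot R$ is a graded matrix algebra over a central graded division algebra. The latter is either $K_*$, or $K_*[y]/(y^2-u)$ with $|y|=1$. The second is central only if $p$ is odd. The dimension of $\overline A$ is a square in the first case, and twice a square in the second.

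Suppose the second case occurs. Graded Azumaya $\pi_*R$-algebras are realized by Azumaya $R$-algebras \cite{BRS}, \cite[Section 3]{GL}. So there is one, $C$, with $\pi_*C=\pi_*R[y]/(y^2-u)$. The reduction of $A\ot C$ has square dimension, so $A\ot C$ splits by Proposition \ref{lift}. Its generic rank $2\dim_\Q\pi_*(A\ot\Q)$ is therefore a square. But $\pi_*(A\ot\Q)$ is a graded matrix algebra over a central division $\Q$-algebra, so its dimension is a nonzero square. This is a contradiction.

So $\overline A$ is a matrix algebra over $K_*$. The same then holds over some finite $k$, and Proposition \ref{lift} applies to $E_k$.
\end{proof}

\section{Descent data and the height stratification}

In this section, $A$ is an Azumaya $L_nS$-algebra and $E=E_{\overline{\F}_p}$. Write $\pi_0E=W(\overline{\F}_p)[[v_1,\dots,v_{n-1}]]$, with $v_0=p$ and $v_n=1$, so that $I_j=(v_0,\dots,v_{j-1})$ cuts out the locus of height $\ge j$. For $0\le j\le n$, put
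$$
B_j=E/v_0\ot_E\cdots\ot_EE/v_{j-1},\qquad C_j=B_j[v_j^{-1}].
$$
Thus $\Spec\pi_0C_j$ is the locus of exact height $j$. Each $E^m$ is even periodic and flat over each of its factors $E$. The ideal $I_j\pi_0E^m$ is the same for all of these factors.

\subsection{Projectivity along the strata}

\begin{lemma}\label{bc}
Let $Y$ be an $\mathbb E_1$-$E$-algebra such that $\pi_*Y$ is killed by $I_j$ and flat over $\pi_*B_j$. For every $E$-module $X$, there is a natural isomorphism
$$
\pi_*Y\ot_{\pi_*B_j}\pi_*(B_j\ot_EX)\cong\pi_*(Y\ot_EX).
$$
\end{lemma}

\begin{proof}
The unit of $Y$ extends to module maps $E/v_i\to Y$ for $i<j$. Their product $B_j\to Y$ induces a natural map from left to right. Both sides are homology theories in $X$, and they agree for $X=E$.
\end{proof}

The first paragraph of the next proof is a form of the freeness theorem of Johnson and Wilson \cite{JW}.

\begin{lemma}\label{strata}
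Let $L$ be a splitting of $A$ over $E$. Then $\pi_*(C_j\ot_EL)$ is a finitely generated projective $\pi_*C_j$-module of positive rank.
\end{lemma}

\begin{proof}
Let $Y=K(j)\ot E$, with $K(0)=\Q$. By Lazard's theorem \cite[Lecture 14]{Lur}, $\pi_*Y$ is faithfully flat over $\pi_*C_j$. The $Y$-module $Y\ot A$ is free, since $K(j)\ot A$ is free over $K(j)$. Lemma \ref{bc} with $X=E\ot A$ shows that $\pi_*(C_j\ot A)$ is flat over $\pi_*C_j$. It is finitely generated and nonzero, so it is projective of positive rank.

Now localize $E$ at a prime of $\pi_0C_j$, and extend $v_0,\dots,v_{j-1}$ to a regular system of parameters $t_1,\dots,t_d$. For a perfect module $X$, let $X_i=\pi_*(X/(t_1,\dots,t_i))$. Let $r_i(X)$ be its generic rank over the quotient of the local ring by $t_1,\dots,t_i$. This rank is the dimension of a homology with field coefficients, so $r_i(\End L)=r_i(L)^2$. The first paragraph gives $r_j(E\ot A)=r_d(E\ot A)>0$. Hence $r_j(L)=r_d(L)>0$.

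Take $X=L$. The $t_{i+1}$-Bockstein spectral sequence starts from $X_{i+1}$, and its last page has rank $r_i$. So $r_i\le r_{i+1}$, and therefore $r_j=\cdots=r_d$. Suppose that $X_{i+1}$ is free and $i\geq j$. A first nonzero differential would be a nonzero endomorphism of a free module over a domain, and would lower the rank. Hence $X_i$ is $t_{i+1}$-torsion-free with free reduction, and so it is free. Since $X_d$ is free, so is $X_j$.
\end{proof}

Let $L_0=L\ot E$ and $L_1=E\ot L$ now denote the two pullbacks of $L$ to $E^1=E\ot E$, and set
$$
N=\Hom_{A\ot E^1}(L_0,L_1).
$$

\begin{prop}\label{algebraic}
The $\pi_*E^1$-module $\pi_*N$ is finitely generated projective of rank one.
\end{prop}

\begin{proof}
Let $E$ act on $N$ through the left factor, and put $N_j=B_j\ot_EN$. This is a perfect module over $B_j\ot E$, whose homotopy ring is $\pi_*E^1/I_j$.

\emph{The strata.} From $L_0\ot_{E^1}N\simeq L_1$ we obtain
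$$
(C_j\ot_EL)\ot_EN\simeq C_j\ot L.
$$
Let $P=\pi_*(C_j\ot_EL)$, which is projective of some rank $r>0$ by Lemma \ref{strata}. The homotopy of the left side is $P\ot_{\pi_*C_j}\pi_*N_j[v_j^{-1}]$. For the right side, apply Lemma \ref{bc} to $Y=C_j\ot E$, viewed as an $E$-algebra through the \emph{right} factor. The homotopy is then the base change of $P$ along the right unit, so it is projective of rank $r$ over $\pi_*Y$. Since $P$ is faithfully projective of rank $r$, it follows that $\pi_*N_j[v_j^{-1}]$ is finitely generated projective of rank one over $\pi_*Y$.

\emph{Gluing.} We show by descending induction that $\pi_*N_j$ is finitely generated projective of rank one over $\Lambda=\pi_*E^1/I_j$. The case $j=n$ was just proved. Let $j<n$, and write $M=N_j$ and $t=v_j$. Then $t$ is a nonzerodivisor in $\Lambda$, and $M/t=N_{j+1}$.

Locally on $\Spec\Lambda_0/t$, the module $\pi_*(M/t)$ lies in a single parity. Every $\pi_*(M/t^r)$ then lies in the same parity. The boundary maps between them have odd degree, so they vanish. For the $t$-completion $\widehat M$, it follows that $\pi_*\widehat M$ is $t$-torsion-free and complete, with reduction $\pi_*(M/t)$. So it is finitely generated projective of rank one over $\widehat\Lambda$.

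Since $M$ is perfect, $\widehat M$ is its base change to the completion of $B_j\ot E$. As $\pi_*M[t^{-1}]$ is projective, this gives
$$
\pi_*\widehat M[t^{-1}]\cong\widehat\Lambda\ot_\Lambda\pi_*M[t^{-1}].
$$
By the Beauville--Laszlo theorem \cite{BL}, the modules $\pi_*\widehat M$ and $\pi_*M[t^{-1}]$ glue to a finitely generated projective $\Lambda$-module $G$ of rank one, with an exact sequence
$$
0\to G\to\pi_*\widehat M\oplus\pi_*M[t^{-1}]\to\pi_*\widehat M[t^{-1}]\to0.
$$
The fracture square $M\simeq\widehat M\times_{\widehat M[t^{-1}]}M[t^{-1}]$ now shows that $\pi_*M\cong G$.
\end{proof}

\subsection{Comparison with the generic point}

\begin{prop}\label{unram}
The image of $\Br(L_nS)\to\Br(\Q)$ is $\Br(\Z_{(p)})$.
\end{prop}

\begin{proof}
By \eqref{connective}, it suffices to show that the class of $A\ot\Q$ vanishes over $\Q_p$. Choose an idempotent $e\in\pi_0(A\ot\Q)$ such that $D=e\pi_*(A\ot\Q)e$ is a central division algebra in degree zero. Let $L$ be a splitting over $E_k$, where $k$ has degree $m$ over $\F_p$. Let $\sigma$ be the Frobenius automorphism of $E_k$. Write $F\subseteq F'$ for the fraction fields of $\pi_0E_{\F_p}\subseteq\pi_0E_k$.

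The graded module $Z=e(\pi_*L\ot_{\pi_0E_k}F')$ has endomorphism ring $D\ot_\Q F'[u^{\pm1}]$. This ring is even, so $Z$ lies in a single parity. After a shift, we may assume that $Z$ is even.

The splitting $\sigma^*L$ is equivalent to $L$ or $\Sigma L$, and parity excludes the second. So $L$ has an $A$-linear, $\sigma$-semilinear automorphism $s$. Its $m$-th power is a $\sigma$-invariant unit of $\pi_0E_k$. Every such unit is a norm, because the extension is finite \'etale over a complete local ring with finite residue field. After rescaling, we may assume that $s^m=1$.

By Galois descent for $Z_0$, the algebra $D\ot_\Q F$ is a matrix algebra. The field $F$ embeds in $\Q_p((v_1))\cdots((v_{n-1}))$, and the Brauer group of a field injects into that of its Laurent series field. So $D\ot_\Q\Q_p$ is a matrix algebra as well.
\end{proof}

\begin{prop}\label{cocycle}
Suppose that $A$ splits over $\Q$. Then there are a splitting $L$ over $E$ and an equivalence of splittings $\psi\colon L_0\simeq L_1$ that satisfies the cocycle condition over $E^2$ up to homotopy.
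\end{prop}

\begin{proof}
Let $V$ be a splitting over $\Q$, shifted so that there is a nonzero map $\lambda\colon V\to\Q$. Let $L$ be a splitting over $E$. By Remark \ref{morita} for $E[p^{-1}]$, after possibly suspending $L$, there is an equivalence of splittings $\varphi\colon L[p^{-1}]\simeq E\ot V$.

Let $J$ be the image of $\lambda\varphi\colon\pi_0L\to\pi_0E[p^{-1}]$. It is finitely generated and nonzero. Multiplying $\varphi$ by a power of $p$, we arrange that $J\subseteq\pi_0E$ and that $J$ contains an element $f$ not divisible by $p$.

Write $O=\pi_0E^1$, and use subscripts $0$ and $1$ for the two pullbacks. The element $\psi=\varphi_1^{-1}\varphi_0$ freely generates $\pi_*N[p^{-1}]$. Since $O$ is torsion-free, Proposition \ref{algebraic} shows that $N$ is even, and that $\pi_0N=\mathfrak n\psi$ for an invertible fractional ideal $\mathfrak n\subseteq O[p^{-1}]$. It also shows that evaluation is an isomorphism $\pi_0N\ot_O\pi_0L_0\cong\pi_0L_1$. Applying $\lambda\varphi_1$ gives
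$$
\mathfrak nJ_0=J_1.
$$

By flatness, $f_0$ and $f_1$ are nonzerodivisors on $O/p$. So $\mathfrak nf_0\subseteq O$ implies $\mathfrak n\subseteq O$, and $\mathfrak n^{-1}f_1\subseteq O$ implies $\mathfrak n^{-1}\subseteq O$. Hence $\mathfrak n=O$, and $\psi$ is an equivalence $L_0\simeq L_1$. The cocycle condition is an equation in a free module of rank one over the torsion-free ring $\pi_0E^2$. It holds after inverting $p$, by the definition of $\psi$.
\end{proof}

\section{The Brauer group of the stack of oriented formal groups of height $\le n$}

\subsection{From Azumaya algebras to cohomology classes}

For any chart $E$, the Bousfield--Kan spectral sequence of $\slo(E^\bullet)$ has the form
\begin{equation}\label{ss}
E_2^{s,2k}=\mathrm H^s(\Mon;\omega^k)\Rightarrow\pi_{2k-s}\Tot\slo(E^\bullet),\qquad k\ge1.
\end{equation}
Any two charts map to their smash product, which is again a chart, and these maps are isomorphisms on the second page. So neither the spectral sequence nor its abutment depends on the chart. For $N\ge n$, the smash product of charts at heights $N$ and $n$ is a chart at height $n$. This defines the restriction maps in $n$.

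Let again $E=E_{\overline{\F}_p}$. Write $\pic$ for the Picard spectrum, so that $\tau_{\ge2}\pic\simeq\Sigma\slo$. By Corollary \ref{splitE}, for each Azumaya $L_nS$-algebra $A$, the cosimplicial space $\Spl_A(E^\bullet)$ is a torsor under $\Omega^\infty\pic(E^\bullet)$. Taking its class defines a homomorphism
$$
c\colon\Br(L_nS)\to\pi_{-1}\Tot\pic(E^\bullet).
$$
It is injective, because $\Spl_A(L_nS)\simeq\Tot\Spl_A(E^\bullet)$ by \eqref{descent}. The same applies to any chart that receives a map from $E$.

\begin{prop}\label{upper}
The map $\mathrm H^2(\Mn;\slo)\to\pi_{-1}\Tot\pic(E^\bullet)$ is injective, and its image contains $c(\Br^{\mathrm{ex}}_n)$.
\end{prop}

\begin{proof}
Omitting $E^\bullet$ from the notation, we have the exact sequence
$$
\pi_0\Tot\pic\to\pi_0\Tot\tau_{\le1}\pic\to\pi_{-2}\Tot\slo\to\pi_{-1}\Tot\pic\to\pi_{-1}\Tot\tau_{\le1}\pic.
$$
For rationally trivial $A$, Proposition \ref{cocycle} provides a point of $\Tot\tau_{\le1}\Spl_A(E^\bullet)$. So $c(A)$ vanishes in the last group.

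It remains to see that the first map is surjective. An element of its target is $E$ or $\Sigma E$, equipped with a descent datum up to homotopy. Modulo the image of $S^1$, it is a line bundle on $\Mon$. The rationalization of this stack is $B\mathbf G_m$, whose Picard group is generated by $\omega$. Modulo the image of $S^2$, the cocycle is therefore the coboundary of a unit of $\pi_0E[p^{-1}]$. Such a unit is a power of $p$ times a unit of $\pi_0E$, so the cocycle is trivial.
\end{proof}

\subsection{From cohomology classes to Azumaya algebras}

Recall that a colimit-preserving functor is \emph{strongly continuous} if its right adjoint also preserves colimits. We need two facts about dualizable presentable stable $\infty$-categories.

\begin{theorem}[{Efimov \cite[Sections 1 and 3]{Efi}}]\label{efimov}
Consider dualizable presentable stable $\infty$-categories and strongly continuous functors.
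\begin{enumerate}[label=(\alph*)]
\item Every compact object of a filtered colimit is a retract of the image of a compact object at some stage.
\item In a short exact sequence, if the two outer terms are compactly generated, then so is the middle one.
\end{enumerate}
\end{theorem}

\begin{prop}\label{lower}
Every $\alpha\in\mathrm H^2(\Mn;\slo)$ is of the form $c(A)$ with $A\in\Br^{\mathrm{ex}}_n$.
\end{prop}

\begin{proof}
The class $\alpha$ defines a descent datum on the $E$-linear $\infty$-category $\Mod_E$. Presentable linear $\infty$-categories satisfy descent along descendable maps \cite[Proposition 3.45]{Mat}. So this datum comes from an invertible $L_n\Sp$-linear $\infty$-category $\mC$, which is in particular dualizable. For an $L_nS$-algebra $R$, write $\mC_R$ for the $R$-modules in $\mC$.

The pullback of $\alpha$ to a commutative $R$ lies in $\pi_{-2}\Tot\slo(R\ot E^\bullet)$. For $R=\Q$, this group is zero because $\omega^k$ has no cohomology on $B\mathbf G_m$ for $k\ge1$. For a Lubin--Tate spectrum $R$ of height $\le n$, it is zero by faithfully flat descent. In both cases, $\mC_R\simeq\Mod_R$.

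We show by induction on $j$ that $\mC_{L_jS}$ is compactly generated. The case $j=0$ was just treated. For $j\ge1$, let $\mathcal K$ be the kernel of $\mC_{L_jS}\to\mC_{L_{j-1}S}$. By Theorem \ref{efimov}(b), it suffices to find a generator of $\mathcal K$ that is compact in $\mC_{L_jS}$.

Let $R$ be the height $j$ Lubin--Tate spectrum over $\F_{p^j}$. Let $F$ be the endomorphism ring of a finite spectrum of type $j$. As $U$ runs through the open normal subgroups of the extended Morava stabilizer group, $R$ is the $K(j)$-local colimit of the rings $R^{hU}$ \cite{DH}. Hence $F\ot R\simeq\varinjlim_UF\ot R^{hU}$. Each $R^{hU}$ is $K(j)$-locally dualizable \cite[Theorem 5.4.4, Proposition 6.2.1]{Rog}, so $F\ot R^{hU}$ is perfect over $L_jS$ \cite[Section 8]{HSt}.

Thus $\mC_{F\ot R}\simeq\Mod_{F\ot R}$ is the filtered colimit of the $\mC_{F\ot R^{hU}}$. By Theorem \ref{efimov}(a), one of these contains a nonzero compact object $X$. Its underlying object is compact in $\mC_{L_jS}$, since $F\ot R^{hU}$ is perfect. It lies in $\mathcal K$, since $L_{j-1}F=0$.

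Suppose that $Y\in\mathcal K$ and $\Hom(X,Y)=0$. By compactness, $\Hom_R(R\ot X,R\ot Y)=0$ in $\mC_R\simeq\Mod_R$. Here $R\ot X$ is a nonzero perfect module, and $R\ot Y$ is torsion for the maximal ideal. The K\"unneth formula for the residue field of $R$ gives $R\ot Y=0$, so $Y=0$ by descendability. Hence $X$ generates $\mathcal K$.

So $\mC$ is invertible and compactly generated. By \cite[Theorem 3.15]{AG}, it is the $\infty$-category of modules over an Azumaya algebra $A$. By construction, $c(A)=\alpha$, and $A$ is rationally trivial.
\end{proof}

\begin{theorem}\label{main}
We have $\Br(L_nS)=\Br(\Z_{(p)})\oplus\Br^{\mathrm{ex}}_n$, and $c$ induces an isomorphism $\Br^{\mathrm{ex}}_n\cong\mathrm H^2(\Mn;\slo)$. Both are natural in $n$.
\end{theorem}

\begin{proof}
The decomposition follows from \eqref{connective} and Proposition \ref{unram}. The isomorphism follows from Propositions \ref{upper} and \ref{lower}. To compare heights $N\ge n$, use the smash product of the two Lubin--Tate spectra as a chart at height $n$. The map $c$ for this chart is injective, and it is compatible with both of the original ones.
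\end{proof}

\subsection{Calculations and chromatic convergence}\label{calc}

Let $F^s$ be the filtration on $\Br^{\mathrm{ex}}_n$ induced by \eqref{ss}. The quotient $F^s/F^{s+1}$ vanishes unless $s=2k+2$ with $k\ge1$. In that case, it is a subquotient of $\mathrm H^{2k+2}(\Mon;\omega^k)$.

We will use the natural equivalence
\begin{equation}\label{stable}
\tau_{[m,2m-1]}\glo(R)\simeq\tau_{[m,2m-1]}R,\qquad m\ge2,
\end{equation}
of \cite[Corollary 5.2.3]{MS}.

\begin{lemma}\label{finite}
There is an integer $s(n)$, depending only on $p$ and $n$, with $F^{s(n)}\Br^{\mathrm{ex}}_n=0$.
\end{lemma}

\begin{proof}
By descendability, the spectral sequence of $\Tot E^\bullet\simeq L_nS$ has a horizontal vanishing line on some page $r$. The term $E_r^{s,t}$ for a cosimplicial spectrum depends only on its truncation $\tau_{[t-r,t+r]}$. By \eqref{stable}, there is therefore an $s(n)$ such that $E_r^{s,s-2}=0$ in \eqref{ss} for all $s\ge s(n)$. So $F^{s(n)}=\bigcap_sF^s$.

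Moreover, each term of total degree $-1$ supports only finitely many nonzero differentials. By complete convergence \cite[IX.5.4]{BK}, the intersection is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}, (i) and (ii)]
We have
$$
\mathrm H^s(\Mon;\omega^k)\cong\mathrm{Ext}^{s,2k}_{E(n)_*E(n)}(E(n)_*,E(n)_*).
$$
This group vanishes unless $p-1$ divides $k$, and it is rationally trivial for $s>0$. With Lemma \ref{finite}, this proves (i).

The assumptions of (ii) imply $p>n+1$. The group then vanishes for $s>n^2+n$ by \cite[Theorem 5.1]{HSa}. The groups in (i) have $s=2k+2\ge2p$, so they all vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}, (iii)]
Use the $2$-complete chart $\mathrm{KU}_2$. Let $G\cong C_2\times\Z$ be the discrete group generated by the Adams operations $\psi^{-1}$ and $\psi^5$. Its action induces a map
$$
\Tot\slo(\mathrm{KU}_2^\bullet)\to\slo(\mathrm{KU}_2)^{hG}.
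$$
On second pages, this is $\mathrm H^*(\mathcal M^{\heartsuit,\le1}_{\mathrm{FG}};\omega^k)\to\mathrm H^*(G;\pi_{2k}\mathrm{KU}_2)$ for $k\ge1$. Both sides vanish rationally. With coefficients reduced modulo $2$, it is the isomorphism $\mathrm H^*_{\mathrm{cts}}(\Z_2^\times;\F_2)\cong\mathrm H^*(G;\F_2)$. So the map is an equivalence.

Let $X=\slo(\mathrm{KU}_2)^{hC_2}$. The following calculation is that of \cite[Section 7.1]{MS} and \cite[Section 7]{GL}. For $s>0$, the group $\mathrm H^s(C_2;\pi_{2k}\mathrm{KU}_2)$ is $\Z/2$ if $s\equiv k$ modulo $2$, and zero otherwise. By \eqref{stable}, the differential $d_3$ agrees with the one for $\mathrm{KO}$ on the rows $k\ge2$. So $E_4^{s,2k}=0$ for $s,k\ge3$.

In total degrees $-1$ and $-2$, this leaves only $E_2^{3,2}$ and $E_2^{6,4}$. The differential $d_3$ between them is zero, since the first detects $\Sigma^4\mathrm{KO}$ in the Picard group of $\mathrm{KO}$. Hence $\pi_{-1}X\cong\pi_{-2}X\cong\Z/2$. The operation $\psi^5$ must act trivially on both. We obtain an exact sequence
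$$
0\to\Z/2\to\pi_{-2}(X^{h\Z})\to\Z/2\to0,
$$
whose middle term is $\Br^{\mathrm{ex}}_1$ by Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}, (iv)]
Let $\mathcal M$ be the stack of all $(p)$-local formal groups. The complement of $\mathcal M^{\heartsuit,\le N}_{\mathrm{FG}}$ in $\mathcal M$ is locally cut out by a regular sequence of length $N+1$. So the local cohomology of $\omega^k$ along it vanishes in degrees $\le N$. Consequently,
$$
\mathrm H^s(\mathcal M^{\heartsuit,\le N}_{\mathrm{FG}};\omega^k)\cong\mathrm H^s(\mathcal M;\omega^k)\qquad\text{for }s<N.
$$
For $s=2k+2$, the right side lies in stem $-2$ of the Adams--Novikov $E_2$-page of the sphere, so it is zero. Hence $\Br^{\mathrm{ex}}_N=F^N\Br^{\mathrm{ex}}_N$.

Restriction preserves the filtration. By Lemma \ref{finite}, the map $\Br^{\mathrm{ex}}_N\to\Br^{\mathrm{ex}}_n$ is therefore zero once $N\ge\max(n,s(n))$. The statement about the limit follows from Theorem \ref{main} and \eqref{connective}.
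\end{proof}

\begin{thebibliography}{Mor2}

\bibitem[ABM]{ABM} C.~Ausoni, H.~\"O.~Bay\i nd\i r, T.~Moulinos, \emph{Adjunction of roots, algebraic $K$-theory and chromatic redshift}, arXiv:2211.16929.

\bibitem[AG]{AG} B.~Antieau, D.~Gepner, \emph{Brauer groups and \'etale cohomology in derived algebraic geometry}, Geom. Topol. 18 (2014).

\bibitem[AMS]{AMS} B.~Antieau, L.~Meier, V.~Stojanoska, \emph{Picard sheaves, local Brauer groups, and topological modular forms}, arXiv:2210.15743.

\bibitem[AuG]{AuG} M.~Auslander, O.~Goldman, \emph{The Brauer group of a commutative ring}, Trans. Amer. Math. Soc. 97 (1960).

\bibitem[BK]{BK} A.~K.~Bousfield, D.~M.~Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem[BL]{BL} A.~Beauville, Y.~Laszlo, \emph{Un lemme de descente}, C. R. Acad. Sci. Paris 320 (1995).

\bibitem[Blo]{Blo} R.~E.~Block, \emph{Determination of the differentiably simple rings with a minimal ideal}, Ann. of Math. 90 (1969).

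\bibitem[BRS]{BRS} A.~Baker, B.~Richter, M.~Szymik, \emph{Brauer groups for commutative $S$-algebras}, J. Pure Appl. Algebra 216 (2012).

\bibitem[DH]{DH} E.~Devinatz, M.~Hopkins, \emph{Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology 43 (2004).

\bibitem[Efi]{Efi} A.~Efimov, \emph{$K$-theory and localizing invariants of large categories}, arXiv:2405.12169.

\bibitem[GL]{GL} D.~Gepner, T.~Lawson, \emph{Brauer groups and Galois cohomology of commutative ring spectra}, Compos. Math. 157 (2021).

\bibitem[Gre]{Gre} R.~Gregoric, \emph{Moduli stack of oriented formal groups and the chromatic filtration}, arXiv preprint, November 2021.

\bibitem[HL]{HL} M.~Hopkins, J.~Lurie, \emph{On Brauer groups of Lubin--Tate spectra I}, preprint, 2017.

\bibitem[HSa]{HSa} M.~Hovey, H.~Sadofsky, \emph{Invertible spectra in the $E(n)$-local stable homotopy category}, J. London Math. Soc. 60 (1999).

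\bibitem[HSt]{HSt} M.~Hovey, N.~Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. 139 (1999).

\bibitem[JW]{JW} D.~C.~Johnson, W.~S.~Wilson, \emph{$BP$ operations and Morava's extraordinary $K$-theories}, Math. Z. 144 (1975).

\bibitem[Lur]{Lur} J.~Lurie, \emph{Chromatic homotopy theory}, lecture notes, 2010.

\bibitem[Mat]{Mat} A.~Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016).

\bibitem[Mor1]{Mor1} I.~Mor, \emph{Picard and Brauer groups of $K(n)$-local spectra via profinite Galois descent}, arXiv:2306.05393.

\bibitem[Mor2]{Mor2} I.~Mor, \emph{The relative Brauer group of $K(1)$-local spectra}, arXiv:2310.07628.

\bibitem[MS]{MS} A.~Mathew, V.~Stojanoska, \emph{The Picard group of topological modular forms via descent theory}, Geom. Topol. 20 (2016).

\bibitem[Rog]{Rog} J.~Rognes, \emph{Galois extensions of structured ring spectra}, Mem. Amer. Math. Soc. 192 (2008).

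\bibitem[Str]{Str} N.~Strickland, \emph{Products on $MU$-modules}, Trans. Amer. Math. Soc. 351 (1999).

\bibitem[To\"e]{Toen} B.~To\"en, \emph{Derived Azumaya algebras and generators for twisted derived categories}, Invent. Math. 189 (2012).

\end{thebibliography}

\end{document}
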